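\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{pr}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{de}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\Sym{\mathfrak{S}}

\begin{document}

\title{The compression functions of Thompson's groups,\\
and the non-embeddability of $V$ in $L^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
{\bf Abstract}
\end{center}
We determine, up to multiplicative constants, the best compression function of
a Lipschitz map from each of Thompson's groups to $L^p$, for $1\le p<\infty$.
With $q=\min(p,2)$, it is $t^{1/q}$ for $F$ and $T$, and $(t/\log t)^{1/q}$
for $V$. For $F$ and $p=2$, this answers in the negative a question of
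Arzhantseva, Guba and Sapir. For $V$ and $p=1$, it shows that $V$ has no
quasi-isometric embedding in $L^1$, nor in the $1$-skeleton of any CAT(0) cube
complex, although it acts properly on such a complex. The same holds for every
finitely generated group containing $V$. We also prove that Farley's action is
the largest cubical action of $V$, and that the nearest neighbour interchange
distance on trees with $n$ leaves has $L^1$-distortion of order $\log n$.

\section{Introduction}

In this article we measure how faithfully the word metrics of Thompson's groups
can be reproduced in a space $L^p$. The answer separates $V$ from $F$ and $T$,
and the difference comes from the spectral theory of the finite symmetric
groups.\\

The groups $F\subset T\subset V$ (cf. \cite{cfp}) consist of homeomorphisms of
the boundary of the binary tree which are induced by isomorphisms between the
complements of two finite subtrees. All three are finitely presented. Farley
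\cite{fa1,fa2} showed that they act properly on Hilbert spaces and on CAT(0)
cube complexes. In the cubical action, an element moves the base vertex by a
distance comparable to its number of carets. For $F$ and $T$ this number is in
turn comparable to the word length (\cite{bcs}, \cite{bcst}), so that these two
groups embed quasi-isometrically in $L^1$. For $V$, the two quantities may
differ by a logarithmic factor (\cite{bir}; see \cite{bbip} for finer
estimates).\\

The quality of a Lipschitz map $f$ from a graph to a Banach space is recorded
by its {\it compression function}
$$\rho_f(t)=\inf\{\,\|f(x)-f(y)\|\;:\;d(x,y)\ge t\,\}.$$
By a criterion of Guentner and Kaminker \cite{gk}, a group admitting a
Lipschitz map to a Hilbert space with $\rho_f(t)/\sqrt t\to\infty$ is exact.
Arzhantseva, Guba and Sapir \cite{ags} proved that $F$ lies at the threshold of
this criterion: the function $\sqrt t$ is attained, and cannot be improved by
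more than a logarithmic factor. They asked whether it can be improved at all,
which would prove that $F$ is exact.\\

Our first goal is to answer this question. The second is to settle its
companion for $V$, where the logarithm lies on the other side of the threshold:
Farley's embeddings give only $\sqrt{t/\log t}$ in Hilbert space and $t/\log t$
in $L^1$, and one has to decide whether another embedding avoids this loss.
Here is the answer (Theorems \ref{FT} and \ref{main}).\\

{\it Main Theorem -- Let $1\le p<\infty$ and $q=\min(p,2)$. Put
$$\varphi_F(t)=\varphi_T(t)=t^{1/q},\qquad
\varphi_V(t)=\Big(\frac{t}{\log t}\Big)^{1/q},$$
and let $G$ be one of the groups $F$, $T$, $V$.
\begin{enumerate}
\item There are a Lipschitz map $f:G\to L^p$ and $c>0$ such that
$\rho_f(t)\ge c\,\varphi_G(t)$ for all $t\ge2$.
\item For every Lipschitz map $f:G\to L^p$ there is a constant $C$ such that
$\rho_f(t)\le C\varphi_G(t)$ for all $t\ge 2$.
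\end{enumerate}
The upper bound for $V$ remains valid for every connected graph of bounded
degree in which $V$ embeds coarsely, and in particular for every finitely
generated group containing $V$.}\\

No equivariance is assumed. The first assertion follows from the works quoted
above; our contribution is the second assertion and the last sentence. Since
the $1$-skeleton of a CAT(0) cube complex embeds isometrically in $\ell^1$ by
means of its hyperplanes, it follows that $V$ has no quasi-isometric embedding
in such a graph, even if the dimension is infinite. The proof has three further
consequences:\\

1. In any action of $V$ on a CAT(0) cube complex, the combinatorial
displacement of a vertex is bounded by a multiple of the number of carets
(Theorem \ref{largest}).\\
\indent 2. The graph of trivalent trees with $n$ labelled leaves, with its
nearest neighbour interchange distance, has $L^1$-distortion of order $\log n$
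(Theorem \ref{nni}).\\
\indent 3. The obstruction in $L^1$ is already present in an elementary
amenable group, namely Houghton's group $H_3$ (Theorem \ref{houghton}).\\

The argument rests on several earlier ideas. Bounding compression by means of
cubes goes back to Enflo \cite{en}, and it was applied to $F$ in \cite{ags}.
The logarithm of \cite{ags} arises because the $m$ edges at a vertex of the
cube have length about $\log m$. We remove it by a martingale decomposition
along the tree, in which the path to a subtree is paid for only once. The use
of expanders against embeddings is due to Gromov, to Linial, London and
Rabinovich \cite{llr}, and to Matou\v sek \cite{ma}. Kassabov \cite{ka} proved
that the symmetric groups can be made into expanders. The group $V$ contains no
coarsely embedded expander, so we use large abelian subgroups instead of
bounded generating sets: a symmetric group has a uniform spectral gap relative
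to five such subgroups, each of which is a cube of the preceding kind. This is
deduced from the theorem of Caputo, Liggett and Richthammer \cite{clr} on the
interchange process and from the detectability lemma of quantum information
theory (\cite{aalv}, \cite{aav}).\\

The plan is the following. Section 2 fixes the notation and recalls Farley's
embedding. In Section 3 we prove the inequality for cubes (Theorem \ref{cube})
and treat $F$ and $T$. Section 4 establishes the spectral gap, proves the
theorem for $V$, and derives its consequences.

\section{Thompson's groups and Farley's embedding}

\noindent{\bf 2.1. Conventions.} Graphs are connected and are identified with
their sets of vertices, endowed with the path metric. Thus a map defined on a
graph is $L$-Lipschitz as soon as it sends the ends of each edge to points at
distance at most $L$. A finitely generated group carries a word length
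$|\cdot|$ and the metric $d(g,h)=|g^{-1}h|$. A map between graphs is
{\it regular} if it is Lipschitz and its fibres have bounded cardinality.
Coarse embeddings of finitely generated groups, and in particular injective
homomorphisms between them, are regular.

The space $L^p$ is the real space $L^p[0,1]$. Every countable subset of a space
$L^p(\mu)$ or of a Hilbert space embeds isometrically in it. The letter $q$
always denotes $\min(p,2)$.

The case $p=1$ will be reduced to the case $p=2$ by a classical device. For
$u\in L^1$, let $\Phi(u)\in L^2([0,1]\times\R)$ be the function
$(x,y)\mapsto{\bf 1}_{y<u(x)}-{\bf 1}_{y<0}$. Then
\begin{equation}\label{snow}
\|\Phi(u)-\Phi(v)\|_2^2=\|u-v\|_1 .
\end{equation}
If $f$ is an $L$-Lipschitz map from a graph to $L^1$, then $\Phi\circ f$ is
$\sqrt L$-Lipschitz and $\rho_{\Phi\circ f}^2=\rho_f$.\\

\noindent{\bf 2.2. The groups and their word metrics.} Let ${\cal C}$ be the
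Cantor set of infinite binary sequences. A finite binary word $w$, possibly
empty, defines the {\it cone} $w{\cal C}$. A homeomorphism $g$ of ${\cal C}$ is
{\it rigid on $w$} if there is a word $w'$ such that $g(w\xi)=w'\xi$ for all
$\xi\in{\cal C}$.

\begin{de}[cf. \cite{cfp}]
The group $V$ consists of the homeomorphisms of ${\cal C}$ which are rigid on
all but finitely many words. Its subgroups $F$ and $T$ consist of the elements
preserving, respectively, the lexicographic order and the associated cyclic
order. The number of words on which $g$ is not rigid is denoted by $N(g)$.
\end{de}

Thus $N(g)=N(g^{-1})$ is the number of carets of either tree in the reduced
tree pair diagram of $g$. Given two lists of pairwise disjoint cones, of the
same length and neither covering ${\cal C}$, some element of $V$ maps the first
list rigidly onto the second. Indeed, the two complements can be divided into
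the same number of cones.

\begin{theo}[\cite{bcs} for $F$, \cite{bcst} for $T$, \cite{bir} for $V$]
\label{length}
There is a constant $C$ such that $|g|\le C\,N(g)$ in $F$ and in $T$, and
$|g|\le C\,N(g)\log(N(g)+1)$ in $V$.
\end{theo}

\noindent{\bf 2.3. The embedding.} We recall Farley's construction \cite{fa1},
in a form close to that of Hughes \cite{hu}.

\begin{pr}\label{farley}
There are a countable set ${\cal W}$ and a map $f$ from $V$ to the finitely
supported functions on ${\cal W}$ such that, for all $1\le q\le 2$,
$$\|f(g)-f(h)\|_q^q=2N(g^{-1}h).$$
\end{pr}

\begin{proof}
Let ${\cal W}$ be the set of maps ${\cal C}\to{\cal C}$ of the form
$\xi\mapsto g(w\xi)$, where $g\in V$ and $w$ is a word. The group $V$ acts on
${\cal W}$ by composition. Let $A\subset{\cal W}$ consist of the maps
$\xi\mapsto w\xi$. By definition $gA\setminus A$ has $N(g)$ elements, and so
$A\setminus gA$ has $N(g^{-1})$ elements. It suffices to set
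$f(g)={\bf 1}_{gA}-{\bf 1}_A$.
\end{proof}

This map is Lipschitz on each of the three groups, and $\ell^q$ embeds
isometrically in $L^p$. Together with Theorem \ref{length}, this proves the
first assertion of the Main Theorem. The case $q=1$ also shows that $N$ is
subadditive. Hence, in each of the three groups,
\begin{equation}\label{sub}
N(g)\le C\,|g| .
\end{equation}

\section{Cubes indexed by the leaves of a tree}

\noindent{\bf 3.1. Lamp systems.} Let $R$ be the rooted tree of height $k\ge1$
in which each vertex other than a leaf has $d\ge2$ children. We write
$\emptyset$ for the root, $R_i$ for the set of the $d^i$ vertices at level $i$,
and $v^-$ for the parent of $v$. The set of leaves is $X=R_k$.

\begin{de}
A lamp system of cost $L$ on $R$, in a finitely generated group $G$, consists
of pairwise commuting elements $(\tau_x)_{x\in X}$ and of elements
$(h_v)_{v\in R}$ of $G$, such that $h_\emptyset=1$ and
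\begin{enumerate}
\item $|h_{v^-}^{-1}h_v|\le L$ for every vertex $v\ne\emptyset$;
\item $|h_x^{-1}\tau_xh_x|\le L$ for every leaf $x$.
\end{enumerate}
For $\epsilon\in\{0,1\}^X$ we put $\tau^\epsilon=\prod_x\tau_x^{\epsilon_x}$.
\end{de}

One may think of $\tau^\epsilon h_v$ as a configuration $\epsilon$ of lamps on
the leaves, with a lamplighter standing at the vertex $v$.\\

\noindent{\bf 3.2. A concentration inequality.} We need a standard consequence
of Burkholder's inequality \cite{bu}. The latter states that for $1<p<\infty$,
real martingale differences $\delta_j$ satisfy
$\E|\sum \delta_j|^p\le K_p^p\,\E(\sum \delta_j^2)^{p/2}$, where $K_p$ depends
only on $p$.

\begin{lem}\label{mart}
Let $1<p<\infty$, and let $\delta_1,\dots,\delta_n$ be martingale differences
on a finite probability space, with values in the ball of radius $b$ of $L^p$.
Then
$$\Big(\E\,\Big\|\sum_j \delta_j\Big\|^p\Big)^{1/p}\le K_p\,b\,n^{1/q}.$$
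\end{lem}

\begin{proof}
Apply Burkholder's inequality at almost every point of $[0,1]$, use the bound
$(\sum \delta_j^2)^{p/2}\le n^{p/q-1}\sum|\delta_j|^p$, and integrate.
\end{proof}

\begin{theo}\label{cube}
Let $1<p<\infty$ and let $f:G\to L^p$ be $1$-Lipschitz. Consider a lamp system
of cost $L$ with $m$ leaves and an element $g\in G$, and put
$u(\epsilon)=f(g\tau^\epsilon)$. If $\epsilon$ is uniformly distributed in
$\{0,1\}^X$, then
$$\big(\E\,\|u-\E u\|^p\big)^{1/p}\le 8K_p\,L\,m^{1/q}.$$
\end{theo}

\begin{proof}
Number the leaves from $1$ to $m$, from left to right. Let $\E_j$ be the
conditional expectation given $\epsilon_1,\dots,\epsilon_j$. The leaves below a
vertex $v$ form an interval $\{a+1,\dots,b\}$, and we set
$\Delta_v=\E_b-\E_a$. If $v$ is not a leaf, then $\Delta_v$ is the sum of the
operators $\Delta_w$ over the children $w$ of $v$.

Define $u_v(\epsilon)=f(g\tau^\epsilon h_v)$, so that
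$u-\E u=\Delta_\emptyset u_\emptyset$. For $1\le i\le k$,
$$\sum_{v\in R_{i-1}}\Delta_vu_v=\sum_{w\in R_i}\Delta_wu_{w^-}
=\sum_{w\in R_i}\Delta_w(u_{w^-}-u_w)+\sum_{w\in R_i}\Delta_wu_w .$$
Adding these identities gives
\begin{equation}\label{dec}
u-\E u=\sum_{i=1}^k\ \sum_{w\in R_i}\Delta_w(u_{w^-}-u_w)
\;+\;\sum_{x\in X}\Delta_xu_x .
\end{equation}

By the first condition on a lamp system, $\|u_{w^-}-u_w\|\le L$ everywhere.
Hence $\Delta_w(u_{w^-}-u_w)$ is bounded by $2L$. Next, since the $\tau_x$
commute, changing the single coordinate $\epsilon_x$ multiplies
$g\tau^\epsilon h_x$ on the right by $(h_x^{-1}\tau_xh_x)^{\pm1}$. This changes
$u_x$ by at most $L$, so $\Delta_xu_x$ is bounded by $L$.

The intervals attached to the vertices of a given level are disjoint.
Therefore, for fixed $i$, the $d^i$ terms of the inner sum in (\ref{dec}), read
from left to right, are martingale differences. So are the $m$ terms of the
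last sum. By Lemma \ref{mart} and the triangle inequality,
$$\big(\E\|u-\E u\|^p\big)^{1/p}\le K_pL\Big(2\sum_{i=1}^kd^{i/q}+m^{1/q}\Big)
\le K_pL\,m^{1/q}\Big(\frac{2}{1-2^{-1/2}}+1\Big),$$
and the last factor is less than $8$.
\end{proof}

\noindent{\bf 3.3. The groups $F$ and $T$.} The case $G=F$, $p=2$ of the next
statement answers the question of \cite{ags}.

\begin{theo}\label{FT}
Let $G$ be $F$ or $T$, and let $1\le p<\infty$. For every Lipschitz map
$f:G\to L^p$ there is a constant $C$ such that $\rho_f(t)\le Ct^{1/q}$ for all
$t\ge2$.
\end{theo}

\begin{proof}
By \S2.1 we may suppose $p>1$. The cones of the words $01$, $010$ and $011$
contain neither the least nor the greatest point of ${\cal C}$. Hence there are
$c_0,c_1\in F$ with $c_i(01\xi)=01i\xi$. Fix also an element $\tau\ne1$ of $F$
supported in $01{\cal C}$.

Let $R$ be the tree of binary words of length at most $k$; it has $m=2^k$
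leaves. For $v=v_1\dots v_i$ put $h_v=c_{v_1}\cdots c_{v_i}$, so that
$h_v(01\xi)=01v\xi$. For a leaf $x$ put $\tau_x=h_x\tau h_x^{-1}$. These
elements are supported in the disjoint cones $01x{\cal C}$, and we obtain a
lamp system whose cost does not depend on $k$.

Let $\epsilon,\epsilon'$ be independent and uniform. By Theorem \ref{cube},
$$\E\,\|f(\tau^\epsilon)-f(\tau^{\epsilon'})\|\le C_1m^{1/q},$$
where $C_1$ does not depend on $k$. With probability at least $1/2$, the
vectors $\epsilon$ and $\epsilon'$ differ in at least $m/2$ places. So there is
such a pair with
$\|f(\tau^\epsilon)-f(\tau^{\epsilon'})\|\le2C_1m^{1/q}$.

If $\epsilon_x\ne\epsilon'_x$, the element
$(\tau^\epsilon)^{-1}\tau^{\epsilon'}$ preserves the cone $01x{\cal C}$ and
acts non-trivially on it, hence is not rigid on $01x$. By (\ref{sub}), our two
points are at distance at least $cm$, for some $c>0$ independent of $k$. Thus
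$\rho_f(cm)\le2C_1m^{1/q}$ for all $m=2^k$, and the theorem follows because
$\rho_f$ is non-decreasing.
\end{proof}

\section{Symmetric groups and the compression of $V$}

\subsection{A spectral gap relative to abelian subgroups}

\noindent{\bf 4.1.1. Expanding families.} Fix an integer $D$ and a number
$c>0$. A {\it $(D,c)$-expanding family} on a finite set $X$ is a list $S$ of at
most $D$ partially defined injections of $X$ into itself, containing the
identity of $X$, such that
$$\Big|\bigcup_{s\in S}s(A)\Big|\ge(1+c)|A|\qquad
\mbox{whenever }A\subset X,\ |A|\le|X|/2 .$$

Put $\Omega=\{0,1\}\times X$. For each $s\in S$ and each $x$ in the domain of
$s$, join $(0,x)$ to $(1,s(x))$ by an edge. We obtain a graph $\Gamma$ of
degree at most $D$, possibly with multiple edges. Each edge $e$ defines a
transposition $\tau_e$ in the symmetric group $\Sym(\Omega)$. The edges coming
from a given $s$ are disjoint, so their transpositions generate an elementary
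abelian $2$-group $A_s$.

For a function $u:\Sym(\Omega)\to L^p$, we denote by $\E u$ its mean, and we
set
$$\|u\|_{(p)}=\big(\E\|u\|^p\big)^{1/p},\qquad
P_su(\sigma)=\frac1{|A_s|}\sum_{a\in A_s}u(\sigma a).$$

\begin{pr}\label{gap}
Let $1<p<\infty$. There is a constant $C$, depending only on $D$, $c$ and $p$,
such that for every $(D,c)$-expanding family and every
$u:\Sym(\Omega)\to L^p$,
$$\|u-\E u\|_{(p)}\le C\sum_{s\in S}\|u-P_su\|_{(p)} .$$
\end{pr}

\noindent{\bf 4.1.2. Two tools.} The first one is the solution of Aldous'
spectral gap conjecture. It is proved for arbitrary non-negative weights on the
edges, so multiple edges are allowed.

\begin{theo}[Caputo--Liggett--Richthammer \cite{clr}]\label{aldous}
Let $\Gamma$ be a finite connected graph with vertex set $\Omega$. The smallest
positive eigenvalue of $\sum_e(1-\tau_e)$ in the regular representation of
$\Sym(\Omega)$ is equal to its smallest positive eigenvalue on
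$\ell^2(\Omega)$, where it acts as the Laplacian of $\Gamma$.
\end{theo}

The second one is the detectability lemma of Aharonov, Arad, Landau and
Vazirani \cite{aalv}. We give the version, and the proof, of Anshu, Arad and
Vidick \cite{aav}.

\begin{lem}\label{detect}
Let $Q_1,\dots,Q_n$ be orthogonal projections of a Hilbert space, each of which
commutes with all but at most $r$ of the others. If
$\phi=(1-Q_1)\cdots(1-Q_n)\psi$, then
$$\sum_i\|Q_i\phi\|^2\le r^2\big(\|\psi\|^2-\|\phi\|^2\big).$$
\end{lem}

\begin{proof}
Put $\psi_{n+1}=\psi$ and $\psi_j=(1-Q_j)\psi_{j+1}$, so that $\psi_1=\phi$.
The numbers $a_j=\|Q_j\psi_{j+1}\|$ satisfy
$\sum a_j^2=\|\psi\|^2-\|\phi\|^2$. If $Q_j$ commutes with $Q_i$, then
$\|Q_i\psi_j\|\le\|Q_i\psi_{j+1}\|$. In any case,
$\|Q_i\psi_j\|\le\|Q_i\psi_{j+1}\|+a_j$. Since $Q_i\psi_i=0$, it follows that
$\|Q_i\phi\|$ is at most the sum of the $a_j$ over the indices $j<i$ for which
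$Q_j$ does not commute with $Q_i$. Now apply the Cauchy--Schwarz inequality and
sum over $i$; each $a_j^2$ occurs at most $r$ times.
\end{proof}

\noindent{\bf 4.1.3. Proof of Proposition \ref{gap}.} We first check that
$\Gamma$ is an expander. Let $B=(\{0\}\times B_0)\cup(\{1\}\times B_1)$ be a
set of vertices with $\delta$ boundary edges. After passing to the complement
if necessary, $|B_0|\le|X|/2$. The edges coming from the identity give
$|B_0\triangle B_1|\le\delta$. Moreover
$|\bigcup_s s(B_0)\setminus B_1|\le\delta$. Hence $c|B_0|\le2\delta$, and
$|B|\le(4/c+1)\delta$. Thus $\Gamma$ is connected and, by Cheeger's inequality,
the smallest positive eigenvalue of its Laplacian is at least some
$\lambda>0$ depending only on $D$ and $c$.

Let $\Sym(\Omega)$ act on its scalar functions by right translations, and put
$Q_e=(1-\tau_e)/2$. Each of these projections commutes with all but at most
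$2D$ of the others. The operator $P_s$ is the product of the $1-Q_e$ over the
edges coming from $s$. Let $M$ be the product of the $P_s$, in any fixed order.
If $\psi$ has mean zero, so has $M\psi$, and Theorem \ref{aldous} and Lemma
\ref{detect} give
$$\frac\lambda2\,\|M\psi\|^2\le\sum_e\|Q_eM\psi\|^2
\le4D^2\big(\|\psi\|^2-\|M\psi\|^2\big).$$
Therefore $M-\E$ has $L^2$-norm at most
$\theta=(1+\lambda/(8D^2))^{-1/2}<1$.

The operator $M^l-\E=(M-\E)^l$ has norm at most $\theta^l$ on $L^2$, and at
most $2$ on $L^1$ and on $L^\infty$. By the Riesz--Thorin theorem, it has norm
at most $1/2$ on the scalar space $L^p(\Sym(\Omega))$, for some $l$ depending
only on $D$, $c$ and $p$. By Fubini's theorem, the same bound holds for
functions with values in $L^p$ and the norm $\|\cdot\|_{(p)}$. The identity
$$u-\E u=(u-M^lu)+(M^l-\E)(u-\E u)$$
now gives $\|u-\E u\|_{(p)}\le2\|u-M^lu\|_{(p)}$. Finally, each $P_s$ is a
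contraction, so a telescoping sum bounds $\|u-M^lu\|_{(p)}$ by
$l\sum_s\|u-P_su\|_{(p)}$.\hfill$\square$

\subsection{The compression function of $V$}

\noindent{\bf 4.2.1. An expanding family of tree automorphisms.} Let $S$ be the
list of the five permutations of $\Z^2$ which send $(a,b)$ to
$$(a,b),\quad(a,a+b),\quad(a,a+b+1),\quad(a+b,b),\quad(a+b+1,b).$$
They act on $X=(\Z/n\Z)^2$ for every $n$. Following Margulis, Gabber and Galil
\cite{gg} proved that
$$\Big|\bigcup_{s\in S} s(A)\Big|\ge
\Big(1+\frac{2-\sqrt3}{4}\Big(1-\frac{|A|}{|X|}\Big)\Big)|A|$$
for all $A\subset X$. So $S$ is a $(5,c)$-expanding family, with $c$
independent of $n$.

We take $n=2^k$. Then $X$ is the set of leaves of the $4$-ary tree $R$ with
levels $R_i=(\Z/2^i\Z)^2$, in which the parent of a vertex is its reduction.
Each $s\in S$ commutes with the reductions, hence is an automorphism of $R$.
Identify $R_i$ with the set of binary words of length $2i$, by interleaving the
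binary digits of the two coordinates, least significant digits first. The
children of $v$ are then the words $v\alpha$, where $\alpha$ has length $2$.

With this identification, $\Omega=\{0,1\}\times X$ is the set of all binary
words of length $2k+1$. Its symmetric group becomes a subgroup $\Sigma_k$ of
$V$, which permutes the corresponding cones rigidly. We write
$$m_k=2^{2k+1},\qquad\mbox{so that}\quad|\Sigma_k|=m_k!\,.$$

\noindent{\bf 4.2.2. The upper bound.} The following statement completes the
proof of the Main Theorem.

\begin{theo}\label{main}
Let $Y$ be a graph of bounded degree admitting a regular map $\iota:V\to Y$,
and let $1\le p<\infty$. For every Lipschitz map $f:Y\to L^p$ there is a
constant $C$ such that
$$\rho_f(t)\le C\Big(\frac t{\log t}\Big)^{1/q}\qquad\mbox{for all }t\ge2 .$$
\end{theo}

The proof goes through two lemmas.

\begin{lem}\label{lamps}
There is a constant $L$ such that, for all $k\ge1$ and $s\in S$, the
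transpositions generating $A_s\subset\Sigma_k$ are the elements $\tau_x$ of a
lamp system of cost $L$ on $R$, in the group $V$.
\end{lem}

\begin{proof}
Let $\tau\in V$ exchange rigidly the cones of $00$ and $01$, and fix the cone
of $1$ pointwise. For each pair of words $\alpha,\beta$ of length $2$, use
\S2.2 to choose $e_{\alpha,\beta}$ and $c_{\alpha,\beta}$ in $V$ such that
$$e_{\alpha,\beta}(00\xi)=0\alpha\xi,\qquad e_{\alpha,\beta}(01\xi)=1\beta\xi,$$
$$c_{\alpha,\beta}(00\xi)=00\alpha\xi,\qquad
c_{\alpha,\beta}(01\xi)=01\beta\xi .$$
Let $L$ be the greatest length of these $33$ elements.

Put $h_\emptyset=1$, and $h_\alpha=e_{\alpha,s(\alpha)}$ for $\alpha\in R_1$.
If $v\ne\emptyset$ and $v\alpha$ is a child of $v$, then
$s(v\alpha)=s(v)\beta$ for some $\beta$, because $s$ is an automorphism of $R$.
We then put $h_{v\alpha}=h_v\,c_{\alpha,\beta}$. By induction, for all
$v\ne\emptyset$,
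$$h_v(00\xi)=0v\xi,\qquad h_v(01\xi)=1s(v)\xi .$$
For a leaf $x$, the element $h_x\tau h_x^{-1}$ is therefore the transposition
of $(0,x)$ and $(1,s(x))$. Both conditions on a lamp system hold by
construction.
\end{proof}

\begin{lem}\label{poincare}
Let $1\le p<\infty$. There is a constant $C_p$ such that, for every
$1$-Lipschitz map $f:V\to L^p$ and every $k\ge1$,
$$\E\,\|f(\sigma)-f(\sigma')\|\le C_p\,m_k^{1/q},$$
where $\sigma$ and $\sigma'$ are independent and uniform in $\Sigma_k$.
\end{lem}

\begin{proof}
Suppose first that $p>1$, and let $u$ be the restriction of $f$ to $\Sigma_k$.
On a coset $\sigma A_s$, the function $P_su$ is the mean of $u$ over this
coset. Apply Theorem \ref{cube}, with $g=\sigma$, to the lamp system of Lemma
\ref{lamps}. Averaging the $p$-th powers over the cosets, we get
$$\|u-P_su\|_{(p)}\le8K_pL\,m_k^{1/q}.$$
Proposition \ref{gap} then bounds $\|u-\E u\|_{(p)}$ by a constant multiple of
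$m_k^{1/q}$. Hence
$$\big(\E\,\|f(\sigma)-f(\sigma')\|^p\big)^{1/p}\le C_p\,m_k^{1/q},$$
which implies the lemma for $p>1$. For $p=1$, apply the last inequality with
exponent $2$ to $\Phi\circ f$, and use (\ref{snow}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\kappa$ bound the cardinality of the fibres of $\iota$, and let $b\ge2$
bound the degree of $Y$. For independent uniform $\sigma,\sigma'\in\Sigma_k$,
the probability that $d(\iota\sigma,\iota\sigma')\le r$ is at most
$\kappa\,b^{r+1}/m_k!$. By Stirling's formula there is $c>0$ such that, for all
large $k$,
$$d(\iota\sigma,\iota\sigma')\ge c\,m_k\log m_k$$
with probability at least $1/2$. Lemma \ref{poincare}, applied to a multiple of
$f\circ\iota$, shows that one of these pairs satisfies
$\|f(\iota\sigma)-f(\iota\sigma')\|\le C_1m_k^{1/q}$, with $C_1$ independent of
$k$. Thus
$$\rho_f(c\,m_k\log m_k)\le C_1m_k^{1/q}.$$
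For large $t$, let $k$ be the least integer with $c\,m_k\log m_k\ge t$. Since
$m_k=4m_{k-1}$, we have $m_k=O(t/\log t)$. As $\rho_f$ is non-decreasing, the
theorem follows.
\end{proof}

\subsection{Three consequences}

\noindent{\bf 4.3.1. The largest cubical action.} In the action of Proposition
\ref{farley} on $\ell^1({\cal W})$, an element $g$ moves the origin by $2N(g)$.
No other action does better, for any element.

\begin{theo}\label{largest}
Let $V$ act by isometries on a metric space $Z$ which embeds isometrically in a
space $L^1(\mu)$, for instance the vertex set of a CAT(0) cube complex with its
combinatorial metric. For every $z\in Z$ there is a constant $C$ such that
$d(z,gz)\le C\,N(g)$ for all $g\in V$.
\end{theo}

\begin{proof}
The function $\ell(g)=d(z,gz)$ is subadditive, so the orbit map is Lipschitz.
By Lemma \ref{poincare}, the mean of $\ell$ on $\Sigma_k$ is $O(m_k)$.
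Averaging the inequality
$\ell(\sigma)\le\ell(\sigma')+\ell(\sigma'^{-1}\sigma)$ over $\sigma'$, we see
that the maximum of $\ell$ on $\Sigma_k$ is $O(m_k)$ as well.

Let $g\ne1$, and let $k\ge1$ be the least integer with $m_k>N(g)$. Subdivide
the tree pair diagram of $g$ until its trees have $m_k$ leaves. Then
$g=f_1\sigma f_2$, where $\sigma\in\Sigma_k$, and where $f_1,f_2\in F$ pass
between these trees and the complete tree of height $2k+1$. We have
$N(f_i)<m_k$, so $\ell(f_i)=O(m_k)$ by Theorem \ref{length}. Since
$m_k\le8N(g)$, the result follows.
\end{proof}

\noindent{\bf 4.3.2. Nearest neighbour interchanges.} Let ${\cal N}_n$ be the
graph whose vertices are the trivalent trees with leaves labelled
$0,\dots,n-1$. Two trees are adjacent if they become equal after contracting an
inner edge in each. We use two results of Li, Tromp and Zhang \cite{ltz}, the
second of which rests on the method of Sleator, Tarjan and Thurston \cite{stt}:
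the diameter of ${\cal N}_n$ is $O(n\log n)$, and a ball of radius $r$ in
${\cal N}_n$ has at most $b^{\,n+r}$ vertices, where $b$ is an absolute
constant.

\begin{theo}\label{nni}
The least bi-Lipschitz distortion of an embedding of ${\cal N}_n$ in $L^1$ is
of order $\log n$.
\end{theo}

\begin{proof}
The upper bound is well known. Send a tree to the indicator function of the set
of bipartitions of the leaves defined by its inner edges. Adjacent trees have
images at distance $2$. If two trees have images at distance $2r$, each has $r$
inner edges whose bipartitions are absent from the other. These edges form
subtrees with $r_1,r_2,\dots$ edges, and the $j$-th one can be corrected by a
path in a copy of ${\cal N}_{r_j+3}$. So the two trees are at distance
$O(r\log n)$.

For the lower bound, choose $k$ with $m_k\le n-1<4m_k$. Choose distinct points
$z_1,\dots,z_{n-1}$ of ${\cal C}$, the first $m_k$ of which lie one in each of
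the cones permuted by $\Sigma_k$. Attach a leaf labelled $0$ to the root of the
infinite binary tree. For $g\in V$, let $\theta(g)\in{\cal N}_n$ be the tree
spanned by this leaf and the ends $g^{-1}(z_i)$, after suppression of the
vertices of valence $2$.

The map $\theta$ is Lipschitz, with a constant independent of $n$. Indeed,
there is an integer $l$ such that the generators of $V$ and their inverses are
rigid on all words of length $l$. If $a$ is a generator, then $\theta(g)$ and
$\theta(ga)$ are assembled from the leaf $0$ and from the same pendant
subtrees, at most $2^l$ in number. Their distance is thus at most the diameter
of some ${\cal N}_j$ with $j\le2^l+1$.

For $\sigma\in\Sigma_k$, the subtree of $\theta(\sigma)$ spanned by the leaves
$0,\dots,m_k$ determines $\sigma$ up to the $2^{m_k-1}$ automorphisms of the
complete binary tree. Hence the probability that
$d(\theta(\sigma),\theta(\sigma'))\le r$ is at most
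$2^{m_k}b^{\,n+r}/m_k!$. It follows that the mean of this distance is at least
$c\,n\log n$, for large $n$. On the other hand, if $f:{\cal N}_n\to L^1$ is
$1$-Lipschitz, the mean of $\|f\theta(\sigma)-f\theta(\sigma')\|$ is $O(n)$ by
Lemma \ref{poincare}.
\end{proof}

\noindent{\bf 4.3.3. Houghton's group.} The group $H_3$ consists of the
permutations of $\{0,1,2\}\times\{1,2,\dots\}$ which are translations far
enough along each of the three rays. It is a finitely generated extension of
$\Z^2$ by the group of finitely supported permutations.

\begin{theo}\label{houghton}
For $p=1$, Theorem \ref{main} remains true with $H_3$ in place of $V$.
\end{theo}

\begin{proof}
By a theorem of Bourgain and Yehudayoff \cite{by}, there are $D$ and $c$ such
that, for every large $m$, the set $X=\{1,\dots,m\}$ carries a
$(D,c)$-expanding family $S$ of {\it increasing} partial injections. The set
$\Omega=\{0,1\}\times X$ lies in the first two rays, so that
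$\Sym(\Omega)\subset H_3$.

For $i=0,1$, let $t_i\in H_3$ send $(i,1)$ to $(2,1)$, shift the rest of the
ray $i$ one step inwards, and shift the ray $2$ one step outwards. Let $\tau$
be the transposition of $(2,1)$ and $(2,2)$. We include these three elements in
the generating set.

We claim that every $a\in A_s$ has length at most $5m$. As $s$ is increasing,
there is a linear order on $\Omega$, extending the orders of the two rays, in
which $(1,s(x))$ immediately follows $(0,x)$ for each $x$ in the domain of $s$.
Transferring the points of $\Omega$ to the ray $2$ in this order is a word $w$
of length $2m$ in $t_0$ and $t_1$. Let $w'$ be obtained from $w$ by applying
$\tau$ just after the transfer of each pair exchanged by $a$. Then
$a=w^{-1}w'$, which proves the claim.

Let $f:H_3\to L^1$ be $1$-Lipschitz, and let $u$ be the restriction of
$\Phi\circ f$ to $\Sym(\Omega)$. By the claim and (\ref{snow}),
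$\|u-P_su\|_{(2)}^2\le5m$. Proposition \ref{gap}, with exponent $2$, now gives
$\E\|f(\sigma)-f(\sigma')\|=O(m)$. This takes the place of Lemma
\ref{poincare}, and the counting argument of Theorem \ref{main} applies
unchanged.
\end{proof}

\subsection{Concluding remarks}

Our results do not decide whether $F$, $T$ or $V$ is exact. They show only that
the criterion of Guentner and Kaminker applies to none of them.

We do not know the best Hilbert compression function of $H_3$. Lemma
\ref{lamps} has no obvious analogue there, since a point of a ray cannot be
reached in logarithmically many steps. Finally, the proof of Theorem \ref{main}
averages over finite subgroups, so it says nothing about the braided versions
of $V$, in which braid groups replace the $\Sigma_k$. Do these groups embed
quasi-isometrically in $L^1$?

\end{document}
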